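\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cT}{\mathcal T}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Unsupervised Fisher discrimination of many\\ log-concave groups in quasi-polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fisher's discriminant analysis separates groups in the metric of their within-group covariance, and it uses the labels to learn that metric. This paper shows that the labels can be dispensed with in quasi-polynomial time, for a growing number of groups and without any parametric assumption. Consider a mixture of $K$ arbitrary log-concave distributions on $\R^p$, with proportions at least $w$ and with equal, or comparable, unknown covariance matrices. If the means are $\mathrm{polylog}(p/w)$ apart in the Mahalanobis distance, then $K$ and the partition are recovered in time $\exp(\mathrm{polylog}(p/w))$. The configuration of the means and the conditioning of the covariance are arbitrary. Without any separation, the same time suffices to list matrices, one of which is within a polylogarithmic factor of the within-group covariance. Known statistical query lower bounds indicate that polynomial time is out of reach. The main step locates the directions in which the mixture ends abruptly, by combining a one-sided semidefinite relaxation with the Gaussian comparison inequality of Bizeul and Klartag.
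\end{abstract}

\section{Introduction}

In high dimension, groups of observations are often well separated along directions which carry little variance. Principal components and Euclidean distances then miss them. When labels are available, Fisher's discriminant analysis~\cite{Fisher} solves the problem by measuring distances with the within-group covariance matrix. It involves only two moments of each group, so its use is not restricted to Gaussian data.

Without labels the problem is circular: the metric is needed to find the groups, and the groups are needed to find the metric. The Fisher-EM algorithm of Bouveyron and Brunet~\cite{BB} alternates between these two tasks. It works well in their experiments, but it depends on its initialization and is not guaranteed to reach the true partition. The question behind that work is the following. \emph{If Fisher's analysis would separate the groups given the labels, can they be found without the labels at a reasonable computational cost?}

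For a fixed number of Gaussian groups the answer is positive. For many groups, the published algorithms that we know of either take time at least exponential in their number $K$, or need the means to be in a special position. Buhai and Steurer~\cite{BS} conjectured that quasi-polynomial time suffices for Gaussian groups with a common covariance, provided that no proportion is too small.

This work gives a positive answer for all log-concave groups, at polylogarithmic separation. The groups may have different shapes, may be skewed and may have bounded supports. The main obstacle is that there is no longer a reference distribution against which moments can be compared. A single uniform distribution on a cube, for instance, has light tails and sharp edges, just like a row of thin clusters. We do not try to tell these two situations apart. We show that a log-concave group has so few sharp edges that the relevant ones can be guessed, and we check the final partition on new data.

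Section~\ref{s:rel} discusses earlier work. Section~\ref{s:model} introduces the model and states the results. Section~\ref{s:alg} describes the algorithm, and Section~\ref{s:fda} applies it to discriminant analysis. Section~\ref{s:concl} lists what remains open. All the proofs are in the Appendix.

\section{Related works}\label{s:rel}

\subsection{Clustering in a known metric}

Spectral methods cluster log-concave mixtures when the Euclidean distances between the means exceed the \emph{largest} standard deviation of the groups by a factor polynomial in $1/w$, where $w$ is the smallest proportion~\cite{AM,KSV}. The sum-of-squares method reduces this factor to a polylogarithmic one in quasi-polynomial time~\cite{HL,KSS}, and the moment certificates which it requires now exist for all log-concave laws~\cite{Sto}. These results need a suitable metric to be given. A single noise direction of large variance destroys their hypothesis, although it has no effect on Fisher's criterion.

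\subsection{Clustering in an unknown metric}

Discriminative versions of $k$-means~\cite{DL} and of the EM algorithm~\cite{BB} learn the metric by local search. The isotropic PCA of Brubaker and Vempala~\cite{BV} is affine invariant and runs in polynomial time. It requires Gaussian groups whose overlap is polynomially small on a whole subspace of dimension $K-1$. Methods based on certified anti-concentration~\cite{BaK,DHKK} allow arbitrary covariances and extend to some non-Gaussian laws~\cite{BKRTV}, but their cost is at least exponential in $K$. Such a cost appears unavoidable when proportions may be exponentially small~\cite{DKS}. For two log-concave groups, Boedihardjo and Xie~\cite{BX} give conditions under which a separating classifier exists.

The two closest works concern Gaussian groups with a common covariance. Buhai and Steurer~\cite{BS} observed that a lower bound on the proportions makes the tails of the mixture informative. In quasi-polynomial time and at separation $C\sqrt{\log(1/w)}$, they obtain the whole partition when the means are collinear or have a polylogarithmic Mahalanobis diameter. In general they obtain a bipartition which separates one pair of groups and may cut the others. Anderson, Bafna, Buhai, Kothari and Steurer~\cite{ABBKS} obtain the whole partition for arbitrary means in time $p^{O(\log^2(1/w))}f(1/w)$, where $f$ is a fourfold exponential.

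\subsection{Origin of the tools}

The geometric input of this work is the comparison of log-concave and Gaussian vectors due to Eldan and Lehec~\cite{EL} (upper bound) and to Bizeul and Klartag~\cite{BK} (lower bound). Applying a Gaussian comparison to a norm defined by pseudo-moments is an idea of Diakonikolas, Hopkins, Pensia and Tiegel~\cite{DHPT}, who use it to bound moments from above. Here it is also used from below, for a non-symmetric gauge. Pseudo-moments of minimal norm come from list-decodable learning~\cite{KKK,RY}, and rounding with a Gaussian vector comes from tensor decomposition~\cite{BKS,MSS}. The choice of a window is the ball-growing argument of~\cite{LR}. Proposition~\ref{p:N} is a version of the known-metric results of~\cite{HL,KSS}. We give it a short proof, modeled on the optimality condition for mixture likelihoods~\cite{Lin}.

\section{Clustering in an unknown discriminative metric}\label{s:model}

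\subsection{The model}

The observations are independent copies of a random vector $Y\in\R^p$, $p\ge2$, with law
\[
P=\sum_{k=1}^K\pi_kP_k .
\]
Each $P_k$ has a log-concave density, with mean $\mu_k$ and covariance matrix $\Sigma_k$. We assume that, for some unknown matrix $\Sigma$,
\begin{equation}\label{e:H}
\pi_k\ge w\qquad\text{and}\qquad \kappa^{-1}\Sigma\preceq\Sigma_k\preceq\Sigma\qquad\text{for all }k .
\end{equation}
Fisher's homoscedastic setting is the case $\kappa=1$. The separation of the mixture is
\[
\Delta=\min_{k\ne l}\big|\Sigma^{-1/2}(\mu_k-\mu_l)\big| ,
\]
where $|\cdot|$ is the Euclidean norm. Up to a factor $\sqrt\kappa$, this is the smallest Mahalanobis distance for the within-group covariance $S_W=\sum_k\pi_k\Sigma_k$.

The algorithm is given $w$, $\kappa$ and an error level $\eta\in(0,1/2)$, but not $K$. All bounds are expressed through the smallest even integer $L$ such that
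\[
L\ge C_0\,\kappa\log\frac{p}{w\eta},
\]
where $C_0$ is a large universal constant. Time is counted in arithmetic operations (see Section~\ref{s:comp}) and includes the number of observations drawn.

\subsection{Main results}

\begin{thm}\label{t:main}
Assume \eqref{e:H} and $\Delta\ge L^{50}$. There is an algorithm running in time $\exp(L^{63})$ which, with probability at least $1-\eta$, returns $K$ and disjoint sets $B_1,\dots,B_K$ such that, after relabeling,
\[
P_k(B_k)\ge1-\eta\qquad\text{for all }k .
\]
Membership in these sets is tested in time $\exp(O(L^2))$.
\end{thm}

If $w$ and $\eta$ are inverse polynomials in $pK$ and $\kappa$ is at most polylogarithmic, then the separation is $\mathrm{polylog}(pK)$ and the time is $\exp(\mathrm{polylog}(pK))$. The exponents have not been optimized. Theorem~\ref{t:main} rests on the next result, which needs no separation.

\begin{thm}\label{t:list}
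Assume \eqref{e:H}. There is a randomized procedure running in time $\exp(L^{48})$ which, with probability at least $\exp(-L^{61})$, returns a matrix $A$ such that
\[
\Sigma\preceq A\preceq L^{90}\,\Sigma .
\]
Hence $\exp(L^{62})$ independent runs produce a list which contains such a matrix with probability at least $1-\eta$.
\end{thm}

A list is unavoidable here. The uniform law on a cube is a single group, and it is also a mixture of $K$ parallel slabs whose variance in one direction is $K^2$ times smaller.

\subsection{Links with existing models and lower bounds}

The discriminative latent mixture models of~\cite{BB} with common variance parameters satisfy \eqref{e:H} with $\kappa=1$. The other ones satisfy it with $\kappa$ equal to the largest ratio between the variances of two groups in a same direction. The present model requires neither Gaussian groups nor an isotropic noise outside the discriminative subspace.

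Both parameters of Theorem~\ref{t:main} are of the right type. First, for two equally likely translates of a Laplace law, every classifier errs with probability at least $\frac12e^{-\Delta/\sqrt2}$. A separation of order $\log(1/\eta)$ is therefore necessary, and one of order $\log p$ is necessary to label $p$ observations exactly. Second, there are mixtures of $K$ thin Gaussian groups, with equal proportions and a common covariance, which statistical query algorithms cannot tell from a single Gaussian without $2^{p^{\Omega(1)}}$ queries or a query of accuracy $p^{-\Omega(\log K)}$~\cite[Theorem 1.2]{DKKLP}. This is evidence that quasi-polynomial time cannot be replaced by polynomial time.

\section{Estimation: the algorithm}\label{s:alg}

The algorithm maintains a matrix $A\succeq\Sigma$ and tries to decrease it. After replacing $Y$ by $A^{-1/2}Y$ we have $\Sigma\preceq I$. Three steps are run in these coordinates:
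\begin{itemize}
\item an N step, which learns a seminorm in which the groups are small and distant means remain distant;
\item a W step, which computes a mean and a covariance in a window around one group;
\item a B step, which finds a thin direction from the boundary of the data.
\end{itemize}
The last two steps make random guesses and succeed with a small probability. Each call uses new observations and new randomness, so the probabilities of success multiply. We put $\rho=L^3$, and $G$ denotes a standard Gaussian vector of $\R^p$.

\subsection{The N step}

For even $q$, let $\cT_q$ be the set of \emph{pseudo-expectations} of degree $q$ on the unit sphere. These are the linear forms $T$ on the polynomials in $u\in\R^p$ of degree at most $q$ such that
\[
T[1]=1,\qquad T[f^2]\ge0\ \ (\deg f\le q/2),\qquad T[(|u|^2-1)f]=0\ \ (\deg f\le q-2).
\]
This compact convex set contains the evaluation $\delta_v$ at each unit vector $v$. The formula
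\[
\|y\|_T=T[\ip uy^q]^{1/q}
\]
defines a seminorm (Lemma~\ref{l:T}). The N step takes $q=L$ and draws $n=e^{L^2}$ differences $Z_j=Y_j-Y_j'$ of independent observations. It returns $T\in\cT_L$ which maximizes, up to an additive error $w^2$, the concave function
\[
\Phi(T)=\frac1n\sum_{j=1}^n\log\big(\rho^L+\|Z_j\|_T^L\big).
\]

\begin{prop}\label{p:N}
Assume \eqref{e:H} and $\Sigma\preceq I$. For every $T\in\cT_L$, every $k$ and every $s\ge2$,
\begin{equation}\label{e:tail}
P_k\big(\|Y-\mu_k\|_T\ge sL\big)\le2^{-s/4}.
\end{equation}
With probability at least $1/2$, the output of the N step satisfies
\begin{equation}\label{e:faith}
|\mu_k-\mu_l|\le2\|\mu_k-\mu_l\|_T+5\rho\qquad\text{for all }k,l .
\end{equation}
\end{prop}

Thus a group has radius about $\rho$ in the new seminorm, whereas its Euclidean radius may be of order $\sqrt p$.

\subsection{The W step}

This step runs the N step, draws an observation $Y_0$, and draws $i$ uniformly in $\{1,\dots,L\}$. Its window is $B=\{y:\|y-Y_0\|_T\le2i\rho\}$. It then draws $e^{L^2}$ observations, and computes the mean $\hat b$ and the covariance $\hat V$ of those which fall in $B$. It returns $\hat b$ and $H=L\hat V+I/8$.

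\begin{prop}\label{p:W}
Assume \eqref{e:H} and $\Sigma\preceq I$, and fix a group $a$. With probability at least $e^{-L}$, we have $|\hat b-\mu_a|\le10L^4$, $H\preceq L^{10}I$ and
\[
\Sigma\preceq H\preceq3L\,\Sigma+\tfrac12I+N
\]
for some matrix $N\succeq0$ of rank at most $L^{10}$.
\end{prop}

The means seen in a window are close to each other, so the local between-group covariance has a small trace. The W step therefore improves the metric in all but polylogarithmically many directions, however large $K$ is.

\subsection{The B step}

The remaining directions are the difficult ones, because the between-group variance hides the thinness of the groups. Put
\[
D=8L^{11},\qquad \delta=L^{-88},\qquad q=L^{46},\qquad R=11L^4,\qquad \theta=\tfrac12(10p)^{-q}.
\]
For a polynomial $f$, let $|f|$ be the Euclidean norm of its coefficients. The B step obtains $\hat b$ from the W step and draws $n=\exp(L^{47})$ observations $Y_j$. Let $\mathcal F$ be the convex set of all $T\in\cT_{q+2}$ such that
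\begin{equation}\label{e:F}
T\big[(R-\ip u{Y_j-\hat b})f^2\big]+R\theta|f|^2\ge0\qquad\text{for all $j$ and all $f$ with }\deg f\le q/2 .
\end{equation}
These linear matrix inequalities relax the condition that all the data lie in the half-space $\{y:\ip u{y-\hat b}\le R\}$. The step finds $T\in\mathcal F$ which minimizes, up to an additive error $4^{-q}$, the squared Frobenius norm of the tensor $M_T=T[u^{\otimes q}]$. With $\|y\|_T=T[\ip uy^q]^{1/q}$, it returns
\[
z=\frac{T[u\,\ip uG^{q-1}]}{\|G\|_T^{q-1}},
\]
which is the gradient of $\|\cdot\|_T$ at a new Gaussian vector $G$.

\begin{prop}\label{p:B}
Assume \eqref{e:H}, $\Sigma\preceq I$ and $\mathrm{Cov}(P)\preceq e^{5L}I$. Assume that at most $D$ eigenvalues of $\Sigma$ are smaller than $L^{-2}$. Fix a unit vector $v$ with $v^t\Sigma v\le\delta$. Then $|z-v|^2\le L^{-15}$ with probability at least $e^{-2q}$.
\end{prop}

This is the central result. In direction $v$ the mixture ends abruptly after its last group, so $\delta_v\in\mathcal F$ when the window is placed at that group. Other directions may be feasible too, such as the normals to the faces of a cube. The proof shows that every feasible $T$ is concentrated on few directions, and that the one of minimal norm cannot neglect $v$.

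\subsection{Iterating the steps}\label{s:iter}

Start from a matrix $A=A_0$ and perform the following two phases. Each step is applied to the data $A^{-1/2}Y$ for the current $A$.
\begin{enumerate}
\item Repeat $8L$ times: run the W step and replace $A$ by $A^{1/2}HA^{1/2}$.
\item Repeat $2L^2$ times: draw $r$ uniformly in $\{0,\dots,D\}$, run the B step $r$ times to get $z_1,\dots,z_r$, and replace $A$ by $A^{1/2}Q^{-1}A^{1/2}$, where
\[
Q=(1-L^{-3})I+4\sum_{i=1}^rz_iz_i^t .
\]
\end{enumerate}

\begin{prop}\label{p:iter}
Assume \eqref{e:H}, $\Sigma\preceq A_0\preceq e^{5L}\Sigma$ and $\mathrm{Cov}(P)\preceq A_0$. With probability at least $\exp(-L^{60})$, the final matrix satisfies $\Sigma\preceq A\preceq L^{89}\Sigma$.
\end{prop}

\subsection{Initialization and model selection}\label{s:init}

\paragraph{Initialization}
The total covariance may exceed $\Sigma$ by an arbitrarily large factor, in which case it cannot serve as $A_0$. But the data then have a very wide gap, and one side of the gap can be discarded. The procedure of Theorem~\ref{t:list} starts with $\Omega=\R^p$ and repeats the following at most $L/2$ times. It samples $P(\cdot\,|\,\Omega)$ by rejection, with at most $e^L$ attempts per point.
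\begin{enumerate}
\item Compute the covariance $\hat S$ of $e^{L^2}$ points of $P(\cdot\,|\,\Omega)$.
\item Run Section~\ref{s:iter} with $A_0=L\hat S$, on points of $P(\cdot\,|\,\Omega)$ to which an independent noise $\mathcal N(0,e^{-4L}\hat S)$ is added. Let $A$ be the result.
\item With probability $1/2$, return $A$. Otherwise let $y$ minimize $y^tAy$ subject to $y^t\hat Sy=1$, and draw $Y_1,Y_2$ from $P(\cdot\,|\,\Omega)$. Intersect $\Omega$ with one of the two half-spaces bounded by $\{x:\ip yx=\ip y{Y_1+Y_2}/2\}$, chosen at random.
\end{enumerate}

\paragraph{Model selection}
The algorithm of Theorem~\ref{t:main} builds $\exp(L^{62})$ independent candidates. For each one, it computes $A$ as above and runs the N step on $A^{-1/2}Y$, with $Y\sim P$. In these coordinates it draws $e^{L/2}$ observations, and keeps a maximal subset $c_1,\dots,c_J$ whose mutual distances for $\|\cdot\|_T$ exceed $8\rho$. The candidate consists of disjoint balls and of their shells:
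\[
B_j=\{y:\|y-c_j\|_T\le2\rho\},\qquad B_j'=\{y:2\rho<\|y-c_j\|_T\le4\rho\}.
\]
A candidate is \emph{accepted} if, among $e^{3L}$ new observations, each ball contains a fraction at least $w/2$ and each shell a fraction at most $e^{-L}$. The output is an accepted candidate with the largest $J$. The reason for this rule is that a ball with an almost empty shell cannot cut a log-concave group.

\subsection{Computational aspects}\label{s:comp}

Operations on real numbers, including matrix diagonalization, are treated as exact. A run is abandoned if it exceeds its time bound or meets an undefined operation. The two convex programs are only solved approximately, by the ellipsoid method~\cite{GLS}.

The uniform law $U$ on the sphere lies in the relative interior of $\cT_q$, and its moments are explicit rational numbers. In the N step one may restrict to $T=(1-t)T'+tU$ with $t=w^2/4$, which loses at most $w^2/2$. Since $U[\ip uy^L]\ge p^{-L/2}|y|^L$, the function $\Phi$ is then $(p^{L/2}/t)$-Lipschitz in $M_T$, whatever the data. The N and W steps thus take time $\exp(O(L^2))$.

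On the successful event of the B step, we have $|Y_j-\hat b|\le\exp(L^{48})$ for all $j$, and $\delta_v$ satisfies \eqref{e:F} with slack $R\theta|f|^2$. Hence $\mathcal F$ contains all the elements of $\cT_{q+2}$ whose moments are within $\exp(-L^{49})$ of those of $\delta_v$. An exactly feasible and nearly optimal point is therefore found in time $\exp(O(L^{47}))$. The time bounds of both theorems follow. They do not depend on $\Sigma$ or on the means.

\section{Application to Fisher's discriminant analysis}\label{s:fda}

\begin{cor}
Let $y_1,\dots,y_n$ be unlabeled independent observations from a mixture satisfying \eqref{e:H}, and define $L$ with $\eta/(2n)$ in place of $\eta$. Suppose that $\Delta\ge L^{50}$ and that further unlabeled observations can be drawn. In time $\exp(L^{64})$, with probability at least $1-\eta$, one recovers the partition of $y_1,\dots,y_n$ exactly. In particular, one obtains the same within- and between-group covariance matrices, the same discriminative axes and the same projections as the supervised Fisher analysis of these $n$ points.
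\end{cor}

This follows from Theorem~\ref{t:main}, run on the further observations, and from a union bound over the $n$ points. In this regime, clustering and visualization in Fisher's subspace are thus both possible without labels or initialization.

\section{Conclusion and further works}\label{s:concl}

For log-concave groups with comparable covariances and polylogarithmic separation, the labels in Fisher's analysis can be replaced by a quasi-polynomial amount of unlabeled data and computation.

The result has three limitations. First, the exponents are far too large for practical use. Second, the separation depends on $\log p$. Theorem~\ref{t:main} therefore proves the conjecture of~\cite{BS} only with polylogarithmic losses in the separation and in the exponent of the time, although for a much larger class of distributions. It also does not supersede~\cite{ABBKS} when $K$ is fixed and $p$ tends to infinity. Third, the time is exponential in a power of $\kappa$. We do not know whether the lower bound on $\Sigma_k$ in \eqref{e:H} can be removed.

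\appendix
\section{Appendix}

The letter $C$ denotes universal constants which do not depend on $C_0$. We use without comment that $C_0$ is large and that
\[
L\ge C_0,\qquad \kappa\le L/C_0,\qquad p/(w\eta)\le e^{L/C_0},\qquad K\le1/w .
\]
Sample sizes are rounded up. We write $\E_k$ for the expectation when $Y\sim P_k$, and $g$ for a standard normal variable. We put $\tau=2^{-L^2/4}$, so that \eqref{e:tail} gives $P_k(\|Y-\mu_k\|_T\ge\rho)\le\tau$.

\subsection{Tools}

The following five facts are known.

\medskip\noindent
(F1) \emph{Gaussian comparison}~\cite{EL,BK}, in the form of~\cite[Theorem 1.2]{Biz}. Let $X$ be a centered log-concave vector in $\R^p$ with covariance $\Gamma$. Let $h\ge0$ be convex and positively homogeneous, not necessarily even. Then
\[
\frac{\E h(\Gamma^{1/2}G)}{C\sqrt{\log p}}\le\E h(X)\le C\sqrt{\log p}\;\E h(\Gamma^{1/2}G).
\]
The cited statement concerns isotropic vectors and gauges. To get this form, apply it to $h\circ\Gamma^{1/2}+\varepsilon|\cdot|$ and let $\varepsilon\to0$. By Jensen's inequality, $\E h(\Gamma^{1/2}G)$ is nondecreasing in $\Gamma$.

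\medskip\noindent
(F2) \emph{Dilation inequality}~\cite{LS}; see also~\cite{Fra}. For a log-concave vector $X$, not necessarily centered, a seminorm $\|\cdot\|$, $r>0$ and $t\ge1$,
\[
\Pr(\|X\|>tr)\le\Pr(\|X\|>r)^{(t+1)/2}.
\]
If $\E\|X\|\le m$, the choice $r=2m$ gives
\begin{equation}\label{e:borell}
\Pr(\|X\|\ge sm)\le2^{-s/4}\ \ (s\ge2),\qquad(\E\|X\|^j)^{1/j}\le Cjm\ \ (j\ge1).
\end{equation}
If $F=\Pr(\|X\|\le r)$, the choice $t=2$ gives
\begin{equation}\label{e:shell}
\Pr(r<\|X\|\le2r)\ge(1-F)-(1-F)^{3/2}\ge F(1-F)/2 .
\end{equation}

\noindent
(F3) A log-concave density on $\R$ with variance $\sigma^2$ is bounded by $1/\sigma$~\cite[Lemma 5.5]{LV}.

\medskip\noindent
(F4) \emph{Gaussian isoperimetry}~\cite{LT}. If $\varphi$ is $\sigma$-Lipschitz and $m$ is a median of $\varphi(G)$, then $\Pr(\varphi(G)>m+\sigma t)\le\Pr(g>t)$ for $t\ge0$.

\medskip\noindent
(F5) Consider a class of sets indexed by $N$ real parameters. If membership is decided by $s$ polynomial inequalities of degree at most $d$, the VC dimension $\nu$ is at most $2N\log_2(8eds)$~\cite{GJ}. If $n\ge C(\nu+1)\varepsilon^{-1}\log(2/\varepsilon)$, then with probability at least $3/4$, every set of the class which contains $n$ independent observations has probability at least $1-\varepsilon$~\cite{BEHW}.

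\begin{lem}\label{l:T}
Let $T\in\cT_q$ and $M_T=T[u^{\otimes q}]$, so that $\|y\|_T^q=\ip{M_T}{y^{\otimes q}}$. Then:
\begin{enumerate}
\item[(i)] $\|M_T\|_F\le1$, and $\|\cdot\|_T$ is a seminorm with $\|y\|_T\le|y|$;
\item[(ii)] $\E\|G\|_T^q=\E g^q$, and $\sqrt q/3\le(\E g^q)^{1/q}\le\sqrt q$;
\item[(iii)] $T[\ip uy^{q-2}]\le\|y\|_T^{q-2}$.
\end{enumerate}
\end{lem}

\begin{proof}
As a $p^{q/2}\times p^{q/2}$ matrix, $M_T$ is positive semidefinite with trace $T[|u|^q]=1$. This gives both bounds in (i). The form $y\mapsto T[\ip uy^q]$ is nonnegative and even. It is convex, since its second derivative in direction $y'$ is $q(q-1)T[(\ip uy^{q/2-1}\ip u{y'})^2]$. Its $q$th root is therefore a seminorm. For (ii), use $\E\ip uG^q=|u|^q\,\E g^q$ and $(q/2)!\le\E g^q\le q^{q/2}$. For (iii), the Cauchy--Schwarz inequality for $T$ shows that the sequence $T[\ip uy^{2j}]$, $0\le j\le q/2$, is log-convex, and its first term is $1$.
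\end{proof}

\subsection{N step}

\begin{proof}[Proof of Proposition~\ref{p:N}]
By (F1) and Lemma~\ref{l:T}, every $T\in\cT_L$ satisfies
\[
\E_k\|Y-\mu_k\|_T\le C\sqrt{\log p}\;\E\|G\|_T\le C\sqrt{L\log p}\le L .
\]
So \eqref{e:tail} follows from \eqref{e:borell}.

For \eqref{e:faith} we may assume $K\ge2$, hence $w\le1/2$. For $k\ne l$, let $J_{kl}$ be the set of indices $j$ such that $Y_j$ comes from group $k$ and $Y_j'$ from group $l$. With probability at least $3/4$, all these sets have at least $w^2n/2$ elements. Given the labels, the vectors $\xi_j=Z_j-(\mu_k-\mu_l)$, $j\in J_{kl}$, are independent, identically distributed and log-concave. By \eqref{e:borell},
\[
\E\|\xi_j\|_{T'}^L\le(CL^2)^L\ \text{ for all }T'\in\cT_L,\qquad \E|\xi_j|^{2L}\le(CL\sqrt p)^{2L}\le e^{L^2/2}.
\]
By Chebyshev's inequality, with conditional probability at least $3/4$, the average of $\xi_j^{\otimes L}$ over each $J_{kl}$ is within Frobenius distance $1$ of its expectation. Since $\|M_{T'}\|_F\le1$, the average of $\|\xi_j\|_{T'}^L$ over $J_{kl}$ is then at most $(CL^2)^L+1\le\rho^L/4$, simultaneously for all $T'$.

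Fix $k,l$ with $\mu_k\ne\mu_l$ and let $v=(\mu_k-\mu_l)/|\mu_k-\mu_l|$. Apply Markov's inequality with $T'=T$ and with $T'=\delta_v$. It gives a set $J\subset J_{kl}$ of at least $w^2n/4$ indices for which $\|\xi_j\|_T\le\rho$ and $|\ip v{\xi_j}|\le\rho$. Let
\[
x=\min_{j\in J}\frac{\ip v{Z_j}^L}{\rho^L+\|Z_j\|_T^L}.
\]
Replace $T$ by $(1-w^2)T+w^2\delta_v$. Every logarithm in $\Phi$ changes by at least $\log(1-w^2)\ge-2w^2$, and those indexed by $J$ change by at least $\log(w^2x)$. If $w^2x\ge1$, the near-optimality of $T$ yields
\[
w^2\ge-2w^2+\tfrac14w^2\log(w^2x).
\]
In all cases $x\le e^{12}w^{-2}\le2^L$. For the index $j$ which attains $x$,
\[
|\mu_k-\mu_l|-\rho\le|\ip v{Z_j}|\le2(\rho+\|Z_j\|_T)\le2(2\rho+\|\mu_k-\mu_l\|_T),
\]
which is \eqref{e:faith}.
\end{proof}

\subsection{W step}

\begin{proof}[Proof of Proposition~\ref{p:W}]
With probability at least $w/4$, \eqref{e:faith} holds and $\|Y_0-\mu_a\|_T\le\rho$. Put $d_k=\|\mu_k-Y_0\|_T$ and $m(t)=\sum_{k:\,d_k\le t}\pi_k$. Since $m(\rho)\ge w>2^{-L}$, some $i\in\{1,\dots,L\}$ satisfies
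\[
m((2i+1)\rho)\le2\,m((2i-1)\rho).
\]
This $i$ is drawn with probability $1/L$. Put $r=2i\rho$ and $m=m(r-\rho)\ge w$. Call a group \emph{inner} if $d_k\le r-\rho$, \emph{near} if $d_k\le r+\rho$, and \emph{far} if it is not near. The near groups have total proportion at most $2m$.

An inner group has $P_k(B)\ge1-\tau$. By \eqref{e:faith}, a near group has $|\mu_k-\mu_a|\le2(r+2\rho)+5\rho\le5L^4$. For a far group put $s=d_k-r>\rho$. Then $P_k(B)\le2^{-s/(4L)}$ and $|\mu_k-\mu_a|\le2s+5L^4$. The Cauchy--Schwarz inequality and \eqref{e:borell} give, for a far group and $j\in\{0,2,4\}$,
\begin{equation}\label{e:far}
\E_k\big[|Y-\mu_a|^j\,1_B\big]\le2^{-s/(8L)}\big(C(\sqrt p+s+L^4)\big)^j\le e^{-L}.
\end{equation}
In particular $2m/3\le P(B)\le3m$.

Let $b$ and $V$ be the mean and the covariance of $P(\cdot\,|\,B)$. Drop the indicator $1_B$ for the near groups and use \eqref{e:far} for the far ones. This gives
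\[
V+(b-\mu_a)(b-\mu_a)^t=\E\big[(Y-\mu_a)(Y-\mu_a)^t\,\big|\,B\big]\preceq3\Sigma+N_0+L^{-2}I,
\]
where
\[
N_0=\frac3{2m}\sum_{k\text{ near}}\pi_k(\mu_k-\mu_a)(\mu_k-\mu_a)^t,\qquad\mathrm{trace}(N_0)\le75L^8 .
\]
Hence $|b-\mu_a|\le9L^4$.

For the lower bound, fix $y\ne0$ and an inner group $k$. By (F3), the event $\ip y{Y-b}^2\ge y^t\Sigma_ky/64$ has $P_k$-probability at least $3/4$. Its intersection with $B$ has $P_k$-probability at least $1/2$. Therefore
\[
y^tVy\ge\frac1{3m}\sum_{k\text{ inner}}\pi_k\frac{y^t\Sigma_ky}{128}\ge\frac{y^t\Sigma y}{384\kappa},
\]
and so $LV\succeq\Sigma$.

The same splitting into near and far groups gives $\E[|Y-\mu_a|^4\,|\,B]\le e^L$. By Chebyshev's inequality, with probability at least $1/2$ we have $|\hat b-b|\le1$ and $\|\hat V-V\|_{\rm op}\le L^{-2}$. Then $|\hat b-\mu_a|\le10L^4$ and
\[
\Sigma\preceq H\preceq3L\Sigma+LN_0+(2/L+1/8)I\preceq L^{10}I .
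\]
At most $300L^9\le L^{10}$ eigenvalues of $LN_0$ exceed $1/4$. Take for $N$ the corresponding part of $LN_0$. The total probability is at least $w/(8L)\ge e^{-L}$.
\end{proof}

\subsection{B step}

\begin{proof}[Proof of Proposition~\ref{p:B}]
Let $a$ maximize $\ip v{\mu_k}$ over $k$. With probability at least $e^{-L}$, we have $|\hat b-\mu_a|\le10L^4$. We condition on such a value of $\hat b$.

\paragraph{The true direction is feasible}
If $Y$ comes from group $k$, then $\ip v{Y-\hat b}\le\ip v{Y-\mu_k}+10L^4$. Since $\E_k|\ip v{Y-\mu_k}|\le L^{-44}$, \eqref{e:borell} shows that $\ip v{Y-\hat b}>R$ has probability at most $2^{-L^{48}/4}$. With probability at least $3/4$, this happens for none of the $n$ observations, and moreover $|Y_j-\hat b|\le\exp(L^{48})$ for all $j$. The latter bound follows from $\mathrm{Cov}(P)\preceq e^{5L}I$ and Chebyshev's inequality. On this event $\delta_v\in\mathcal F$, and the program is solved as explained in Section~\ref{s:comp}.

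\paragraph{A one-sided gauge}
For $T\in\cT_{q+2}$ define
\[
h_T(y)=\max\Big\{0,\ \sup_{f\ne0,\ \deg f\le q/2}\frac{T[\ip uyf^2]}{T[f^2]+\theta|f|^2}\Big\}.
\]
This function is nonnegative, convex and positively homogeneous. For a unit vector $y$ we have $T[(1-\ip uy)f^2]=\frac12T[|u-y|^2f^2]\ge0$, so $h_T(y)\le|y|$ for all $y$. The constraints \eqref{e:F} say exactly that $h_T(Y_j-\hat b)\le R$ for all $j$.

We claim that
\begin{equation}\label{e:two}
\|y\|_T\le\max\{1,\,2h_T(y),\,2h_T(-y)\}\qquad\text{whenever }\ \textstyle\sum_i|y_i|\le10p .
\end{equation}
Let $t=\|y\|_T$ and suppose $t\ge1$. Put $x=\ip uy$ and $f_\pm=x^{q/2-1}(x\pm t)$. Since $t\le10p$, the coefficients of $f_\pm$ have $\ell_1$ norm at most $2(10p)^{q/2}$, so $\theta|f_\pm|^2\le2$. Also, by Lemma~\ref{l:T}(iii),
\[
T[xf_+^2]+T[-xf_-^2]=4t^{q+1},\qquad T[f_+^2]+T[f_-^2]=2t^q+2t^2\,T[x^{q-2}]\le4t^q .
\]
Apply the definition of $h_T(y)$ to $f_+$ and that of $h_T(-y)$ to $f_-$, and add. This gives
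\[
4t^{q+1}\le\max\{h_T(y),h_T(-y)\}\,(4t^q+4),
\]
and \eqref{e:two} follows.

\paragraph{From the sample to group $a$}
The condition $h_T(y)\le R$ states that a symmetric matrix of size $N\le(p+1)^{q/2}$ is positive semidefinite. The entries of this matrix have degree at most $2$ in $(T,y)$. The condition is thus equivalent to $N$ sign conditions on the coefficients of the characteristic polynomial, each of degree at most $2N$. There are at most $(p+1)^{q+2}$ parameters. By (F5), the sets $\{y:h_T(y-\hat b)\le R\}$ have VC dimension at most $\exp(L^{47}/2)$. With probability at least $3/4$, every $T\in\mathcal F$ therefore satisfies
\[
P\big(h_T(Y-\hat b)>R\big)\le e^{-L}.
\]
Assume this event as well, let $T$ be the computed solution, and write $h=h_T$ and $\|\cdot\|=\|\cdot\|_T$. Since $h\le|\cdot|$, the Cauchy--Schwarz inequality gives
\[
\E_ah(Y-\hat b)\le R+(e^{-L}/w)^{1/2}(p+100L^8)^{1/2}\le R+1 .
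\]
Hence $\E_ah(Y-\mu_a)\le R+1+|\hat b-\mu_a|\le22L^4$.

\paragraph{From group $a$ to the Gaussian}
The lower bound in (F1) gives $\E h(\Sigma_a^{1/2}G)\le L^{9/2}$. Let $\Pi$ be the projector on the eigenvectors of $\Sigma$ with eigenvalues at least $L^{-2}$. By \eqref{e:H}, $\Sigma_a\succeq L^{-3}\Pi$. As $I-\Pi$ has rank at most $D$,
\[
\E h(G)\le\E h(\Pi G)+\E|(I-\Pi)G|\le L^6+\sqrt D\le2L^6 .
\]
By Markov's inequality, each of the three events $h(G)>20L^6$, $h(-G)>20L^6$ and $\sum_i|G_i|>10p$ has probability at most $1/10$. So \eqref{e:two} shows that the median $m$ of $\|G\|$ is at most $40L^6$. By (F4),
\begin{equation}\label{e:width}
\E\|G\|\le m+1\le L^7 .
\end{equation}

\paragraph{The solution is concentrated}
The first moment \eqref{e:width} is much smaller than $\gamma=(\E\|G\|^q)^{1/q}$, which equals $(\E g^q)^{1/q}\ge L^{23}/3$ by Lemma~\ref{l:T}(ii). Let $\sigma=\max_{|y|=1}\|y\|$. Minkowski's inequality and (F4) give
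\[
\gamma\le m+\big(\E(\|G\|-m)_+^q\big)^{1/q}\le m+\sigma\gamma .
\]
Therefore $\sigma\ge1-3L^{-16}$. Note also that $\|M_T\|_F\ge\sigma^q$.

\paragraph{The solution does not neglect $v$}
Let $M^\circ$ be the point of minimal Frobenius norm in the compact convex set $\{M_{T'}:T'\in\mathcal F\}$. Every point $M$ of this set satisfies $\ip{M^\circ}M\ge\|M^\circ\|_F^2$. With $M=M_T$, this gives $\|M_T-M^\circ\|_F^2\le\|M_T\|_F^2-\|M^\circ\|_F^2\le4^{-q}$. With $M=v^{\otimes q}$, it gives
\[
\|v\|^q=\ip{M_T}{v^{\otimes q}}\ge\|M^\circ\|_F^2-2^{-q}\ge\sigma^{2q}-2^{1-q}\ge\tfrac12\sigma^{2q}.
\]
Hence $\|v\|\ge2^{-1/q}\sigma^2\ge1-7L^{-16}$.

\paragraph{Rounding}
Write the new Gaussian vector as $G=gv+G'$, where $G'\perp v$ is independent of $g$. By Jensen's inequality and \eqref{e:width}, $\E\|G'\|\le L^7$. So with probability at least $e^{-q}/2$ we have both $g\ge\sqrt q=L^{23}$ and $\|G'\|\le2L^7$.

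As $z$ is the gradient of the seminorm at $G$, we have $\ip zG=\|G\|$ and $\ip zy\le\|y\|$ for all $y$. In particular $|z|\le1$, and
\[
g\ip zv=\|G\|-\ip z{G'}\ge g\|v\|-2\|G'\| .
\]
Thus $\ip zv\ge1-11L^{-16}$ and $|z-v|^2\le22L^{-16}\le L^{-15}$. The total probability is at least $e^{-L}\cdot\frac12\cdot\frac12e^{-q}\ge e^{-2q}$.
\end{proof}

\subsection{Iterating the steps}

\begin{proof}[Proof of Proposition~\ref{p:iter}]
Suppose that all the W steps of the first phase succeed. In the original coordinates, Proposition~\ref{p:W} reads
\[
\Sigma\preceq A_{t+1}\preceq3L\Sigma+\tfrac12A_t+N_t,\qquad A_{t+1}\preceq L^{10}A_t,
\]
where $N_t\succeq0$ has rank at most $L^{10}$. Since $2^{-8L}e^{5L}\le1$, after $8L$ rounds we have
\[
\Sigma\preceq A\preceq7L\Sigma+N,\qquad\mathrm{rank}(N)\le D,\qquad A\preceq L^{80L}e^{5L}\Sigma\preceq e^{L^2}\Sigma .
\]
Let $\tilde\Sigma=A^{-1/2}\Sigma A^{-1/2}$. All its eigenvalues lie in $[e^{-L^2},1]$, and at most $D$ of them are smaller than $1/(7L)$.

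Consider a round of the second phase. Suppose that $\tilde\Sigma\preceq I$ and that at most $D$ eigenvalues of $\tilde\Sigma$ are smaller than $L^{-2}$. Since $\mathrm{Cov}(P)\preceq e^{5L}\Sigma\preceq e^{5L}A$, Proposition~\ref{p:B} applies. Let $v_1,\dots,v_r$ be an orthonormal eigenbasis for the eigenvalues of $\tilde\Sigma$ which are at most $\delta$, and let $\Pi$ be the projector on their span. With probability at least $e^{-2qD}/(D+1)$, the algorithm draws this value of $r$ and obtains $|z_i-v_i|^2\le L^{-15}$ for all $i$.

The new matrix $\tilde\Sigma$ has the same eigenvalues as $\tilde\Sigma^{1/2}Q\tilde\Sigma^{1/2}$. These are at most
\[
1-L^{-3}+4\sum_{i}z_i^t\tilde\Sigma z_i\le1-L^{-3}+4D(2\delta+2L^{-15})\le1 .
\]
In the other direction, $\ip{z_i}y^2\ge\frac12\ip{v_i}y^2-L^{-15}|y|^2$ for all $y$, so
\[
Q\succeq(1-2L^{-3})I+2\Pi .
\]
As $\Pi$ commutes with $\tilde\Sigma$, two consequences follow. Each ordered eigenvalue is multiplied by at least $1-2L^{-3}$. The smallest eigenvalue $\lambda$ is replaced by a value at least $\min\{2\lambda,\delta/2\}$.

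Since $(1-2L^{-3})^{2L^2}\ge1/2$, at most $D$ eigenvalues are smaller than $1/(14L)$ at any time. The hypotheses of the round therefore persist. After $2L^2$ rounds, the smallest eigenvalue is at least $\min\{4^{L^2}e^{-L^2},\delta/2\}=\delta/2\ge L^{-89}$. The total probability is at least
\[
e^{-8L^2}\big(e^{-2qD}/(D+1)\big)^{2L^2}\ge\exp(-L^{60}).\qedhere
\]
\end{proof}

\subsection{Initialization and model selection}

\begin{proof}[Proof of Theorem~\ref{t:list}]
For a nonempty set $\mathcal K$ of groups, let $P_{\mathcal K}$ be their normalized mixture. It satisfies \eqref{e:H} with the same $\Sigma$. We first analyze one pass through the loop of Section~\ref{s:init}, assuming that the points are drawn exactly from $P_{\mathcal K}$.

Let $S$ and $\mu$ be the covariance and the mean of $P_{\mathcal K}$. Then $\Sigma\preceq\kappa S$. For $k\in\mathcal K$ we have $\E_k|S^{-1/2}(Y-\mu)|^2\le p/w$, so the fourth moment of $|S^{-1/2}(Y-\mu)|$ is at most $Cp^2/w^2$ by \eqref{e:borell}. By Chebyshev's inequality, $S/2\preceq\hat S\preceq2S$ with probability at least $1/2$.

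Put $\lambda=e^{-4L}$. After the noise is added, the groups are still log-concave, and they satisfy \eqref{e:H} with $\Sigma'=\Sigma+\lambda\hat S$. Moreover $\Sigma'\preceq A_0\preceq e^{5L}\Sigma'$ and $S+\lambda\hat S\preceq A_0$. By Proposition~\ref{p:iter}, $\Sigma'\preceq A\preceq L^{89}\Sigma'$ with probability at least $\exp(-L^{60})$. There are now two cases.

\emph{Case 1: $\lambda\hat S\preceq\Sigma$.} Then $\Sigma\preceq A\preceq2L^{89}\Sigma\preceq L^{90}\Sigma$. We call the pass successful if it returns $A$. This case always occurs when $|\mathcal K|=1$, because then $S\preceq\Sigma$.

\emph{Case 2: some $x$ satisfies $x^t\Sigma x<\lambda x^t\hat Sx$.} Then $x^tAx\le2L^{89}\lambda\,x^t\hat Sx$. So the minimizer $y$ satisfies
\[
y^t\Sigma y\le y^tAy\le e^{-3L},\qquad y^tSy\ge1/2 .
\]
The projected means $\ip y{\mu_k}$, $k\in\mathcal K$, thus have variance at least $1/4$ and range at least $1$. Two consecutive ones differ by at least $1/K\ge w$. By \eqref{e:borell},
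\[
P_k\big(|\ip y{Y-\mu_k}|\ge w/4\big)\le\exp(-e^L)\qquad\text{for all }k .
\]
With probability at least $w^2/2$, the points $Y_1$ and $Y_2$ come from the two groups which border this gap, and their projections are within $w/4$ of the projected means. The cut is then at distance at least $w/4$ from all the projected means of $\mathcal K$. Each group of $\mathcal K$ has mass at most $\exp(-e^L)$ on the wrong side of the cut. We call the pass successful if this happens and if the procedure continues with the side containing fewer groups of $\mathcal K$ (either side in case of a tie). These groups form the new set $\mathcal K$, which is nonempty and at most half as large.

In both cases the pass succeeds with probability at least $2\exp(-2L^{60})$.

After any number of successful passes, each group of $\mathcal K$ has $P_k(\Omega)\ge1-L\exp(-e^L)$, and every other group has $P_k(\Omega)\le\exp(-e^L)$. So $P(\cdot\,|\,\Omega)$ is within total variation distance $\exp(-e^{L/2})$ of $P_{\mathcal K}$. Rejection sampling fails for a given point with probability at most $\exp(-e^{L/2})$ as well. A pass uses at most $\exp(L^{48})$ points, so the actual pass succeeds with probability at least $\exp(-2L^{60})$. Case 1 is reached within $1+\log_2K\le L/2$ passes, which proves the theorem.
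\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
\emph{A correct candidate exists.} Suppose that $\Sigma\preceq A\preceq L^{90}\Sigma$ and that the N step succeeds. In the coordinates $A^{-1/2}Y$, the means are at least $L^{-45}\Delta\ge L^5$ apart. By \eqref{e:faith}, $\|\mu_k-\mu_l\|_T\ge100\rho$ for $k\ne l$.

With probability at least $1/2$, the $e^{L/2}$ observations meet all the groups, and each lies within $\rho$ of its own mean for $\|\cdot\|_T$. Exactly one center $c_k$ is then kept in each group. A point within $\rho$ of $\mu_k$ lies in $B_k$ and in no shell. Hence $J=K$, $P_k(B_k)\ge1-\tau$ and $P(B_k')\le\tau$ for all $k$. By Theorem~\ref{t:list}, each candidate has these properties with probability at least $\frac14\exp(-L^{61})$. At least one of the $\exp(L^{62})$ candidates has them, except with probability $e^{-2L}$.

\emph{Accepted candidates do not cut groups.} By Hoeffding's inequality and a union bound, except with probability $e^{-2L}$, the empirical frequencies of all the balls and shells of all the candidates are within $e^{-L}/2$ of their probabilities. The correct candidate is then accepted, and every accepted candidate satisfies
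\[
P(B_j)\ge w/3,\qquad P(B_j')\le2e^{-L}\qquad\text{for all }j .
\]
For each $j$, some group $k$ has $F=P_k(B_j)\ge w/3$, and this group has $P_k(B_j')\le2e^{-L}/w$. Inequality \eqref{e:shell}, applied to $Y-c_j$ with $r=2\rho$, gives
\[
1-F\le12e^{-L}/w^2\le\eta<1/2 .
\]
The balls of a candidate are disjoint, so distinct balls receive distinct groups. Therefore $J\le K$ for every accepted candidate. The selected candidate has $J=K$, and each group has mass at least $1-\eta$ in its own ball. The probability of failure is at most $2e^{-2L}\le\eta$.
\end{proof}

\end{document}
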